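\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dlog}{\operatorname{dlog}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}

\title{Holomorphic versus flat connections: Differential graded modules,
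a rank two counterexample to Atiyah's question, and structure groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Atiyah's question asks whether a holomorphic vector bundle on a compact K\"ahler
manifold which admits a holomorphic connection must also admit a flat one. We show
that the answer is negative in the smallest possible rank and dimension, by
constructing an explicit bundle of rank two on a smooth projective surface. The
bundle is neither a subbundle nor a quotient of any flat bundle, and it stays
non-flat after pull-back along every surjective map from a compact K\"ahler manifold.

We then settle the question for every connected linear algebraic structure group:
the answer is positive exactly when the group is solvable. The method is to treat a
connection as the differential of a module, to split it into components, and to glue
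local solutions of the component equations by a change of splitting.

\medskip\noindent
\textbf{Keywords:} holomorphic connection, flat bundle, Atiyah class, differential
graded module, representation up to homotopy, Weil algebra, fibred surface.
\end{abstract}

\section{Introduction}

A connection makes it possible to differentiate the sections of a bundle. In smooth
geometry connections always exist, and flat ones are rare. In complex geometry the
mere existence of a holomorphic connection is a strong condition: on a compact
K\"ahler manifold it forces all rational Chern classes to vanish, just as flatness
does. This work shows that the two conditions are nevertheless different.

\paragraph*{Holomorphic and flat connections -- A historical overview}
A \emph{holomorphic connection} on a holomorphic vector bundle $E\to Y$ is a
$\C$-linear map of sheaves $\nabla\colon E\to\Omega^1_Y\otimes E$ satisfying the
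Leibniz rule. We call $E$ \emph{flat} if it has a holomorphic connection with zero
curvature, or equivalently if it comes from a representation of $\pi_1(Y)$. Weil
\cite{We38} described the flat bundles on a compact Riemann surface. Atiyah
\cite{At57} introduced the obstruction to the existence of a holomorphic connection
in any dimension, and the following problem goes back to his paper.

\begin{question*}
Let $E$ be a holomorphic vector bundle on a compact K\"ahler manifold. If $E$ admits
a holomorphic connection, is $E$ flat?
\end{question*}

The answer is positive on curves, which carry no holomorphic $2$-forms, and for line
bundles, by Hodge theory. It is positive on complex tori by work of Matsushima
\cite{Ma59} and Morimoto \cite{Mo59}, and for semistable bundles on projective
manifolds by work of Simpson \cite{Si92}. Biswas \cite{Bi98} obtained a positive
answer under assumptions on the tangent bundle and the N\'eron--Severi group, and
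Biswas and Dumitrescu \cite{BiDu24} did so for all compact K\"ahler Calabi--Yau
manifolds. We know of no earlier counterexample on a compact K\"ahler manifold, in
any rank or dimension.

\paragraph*{Differential graded modules and changes of splitting}
Our approach has a parallel in the theory of representations up to homotopy
\cite{GrMe10,ArCr12}, in the form developed in Papantonis' thesis \cite{Pa21} and in
\cite{JMP20}. There a representation is a single differential $\D$ on a module. A
splitting turns $\D^2=0$ into a list of equations for components, and a change of
splitting acts on these components by an explicit unipotent map
\cite[\S6.2, \S6.5]{Pa21}.

For a bundle of rank two, a holomorphic connection solves three such equations and a
flat connection solves three more. We solve the first three on two open subsets of a
fibred surface, using two different ways of lifting a $1$-form from the fibres to the
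total space. The change of splitting which compares the two solutions becomes the
transition function of our bundle. The fourth equation would force this transition
function to be a coboundary on the fibres, and it is not.

\paragraph*{New results}

\begin{thmA}
There are a smooth projective surface $X$ and a holomorphic vector bundle $E\to X$ of
rank two with trivial determinant such that:
\begin{enumerate}
\item[(i)] $E$ admits a holomorphic connection which preserves the trivialisation of
$\det E$;
\item[(ii)] $E$ is neither a subbundle nor a quotient bundle of a flat bundle. In
particular, $E$ is not flat, and neither is $E\oplus E'$ for any bundle $E'$;
\item[(iii)] $\pi^*E$ is not flat for any surjective holomorphic map
$\pi\colon Y\to X$ from a compact K\"ahler manifold.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $G$ be a connected complex linear algebraic group.
\begin{enumerate}
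\item[(i)] If $G$ is solvable, then every principal $G$-bundle with a holomorphic
connection on a compact K\"ahler manifold admits a flat holomorphic connection.
\item[(ii)] If $G$ is not solvable, then in every dimension $m\geq2$ there is a
principal $G$-bundle on a smooth projective variety which admits a holomorphic
connection but no flat one.
\end{enumerate}
\end{thmB}

Taking $G=\GL_r(\C)$, Atiyah's question has a positive answer in dimension $m$ and
rank $r$ if and only if $\min(m,r)\leq1$.

\paragraph*{Outline}
\begin{itemize}
\item \underline{Section \ref{S:prelim}} collects facts on K\"ahler manifolds and on
one flat bundle over a curve.
\item \underline{Section \ref{S:dg}} derives the component equations and their
transformation rule.
\item \underline{Section \ref{S:example}} constructs $X$, $E$ and the connection.
\item \underline{Section \ref{S:flat}} gives two independent proofs that $E$ is not
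flat, and proves Theorem B.
\item \underline{Section \ref{S:conclusion}} lists open problems, and
\underline{Appendix \ref{S:comp}} contains the computations.
\end{itemize}

\paragraph*{Relation to other work}
The method described above has a parallel in \cite{Pa21}. That work does not consider
Atiyah's question, and we derive all the formulae we need. Several other ingredients
are classical. The flat bundle that we modify is Gunning's \cite{Gu67}. The surface
is a covering of the plane branched along a complete quadrilateral, as in
\cite{Hi83}, and its fibres are curves of hypergeometric type \cite{DeMo86}. Lemma
\ref{L:CdF} is the argument of Castelnuovo--de Franchis and Bogomolov \cite{Bo79}.
Part (i) of Theorem B is essentially known \cite{Si92,BiSu04}, and we include a short
proof for completeness. The new results are Theorem A and part (ii) of Theorem B.

\paragraph*{Notation and conventions}
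Manifolds are connected, unless they occur as fibres. The symbol $A^{p,q}$ denotes
smooth forms of type $(p,q)$, and $\dlog u=du/u$. In a frame $(e_1,e_2)$ a connection
is written $d+A$, where $\nabla e_j=\sum_iA_{ij}e_i$, and its curvature is
$dA+A\wedge A$. An \emph{$\SL_2$-connection} is one which preserves a given
trivialisation of the determinant.

\begin{center}
Summary of answers to Atiyah's question\\[4pt]
\begin{tabular}{||c|c|c||}
\hline
\textbf{Setting} & \textbf{Answer} & \textbf{Source}\\ \hline\hline
dimension one, or rank one & yes & \cite{At57}\\ \hline
semistable bundle, projective base & yes & \cite{Si92}\\ \hline
complex torus, or Calabi--Yau base & yes & \cite{Ma59,Mo59,BiDu24}\\ \hline
solvable structure group & yes & \cite{Si92,BiSu04}, Theorem B\\ \hline
rank $\geq2$ and dimension $\geq2$ & no & Theorems A and B\\ \hline
non-solvable structure group & no & Theorem B\\ \hline
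\end{tabular}
\end{center}

\section{Preliminaries}\label{S:prelim}

This section recalls the classical material used later.

\subsection{Forms on K\"ahler manifolds}

Let $Y$ be a compact K\"ahler manifold. We use the following standard facts.
Holomorphic forms on $Y$ are closed, and a non-zero antiholomorphic $1$-form is not
$\dbar$-exact. A line bundle with a holomorphic connection has zero real first Chern
class \cite{At57}, and hence carries a flat Hermitian metric. Finally, the
$\partial\dbar$-lemma holds with coefficients in a unitary flat bundle: a form which
is $\partial$-exact and $\dbar$-closed is $\partial\dbar$-exact.

\begin{lemma}\label{L:CdF}
Let $h\colon Y\to C$ be a surjective holomorphic map onto a compact Riemann surface,
and let $M$ be a line bundle on $C$ with $h^0(M)\geq2$. Then every
$\theta\in H^0(Y,\Omega^1_Y\otimes h^*M^{-1})$ satisfies $\theta\wedge dh=0$.
\end{lemma}
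\begin{proof}
Take linearly independent sections $s_1,s_2$ of $M$. The holomorphic $1$-forms
$\theta s_1$ and $\theta s_2$ are closed, so
$0=d(\theta s_1)=h^*d(s_1/s_2)\wedge\theta s_2$. Since $s_1/s_2$ is not constant,
$\theta\wedge dh$ vanishes on a dense open set, and hence everywhere.
\end{proof}

\subsection{The uniformising bundle of a Fermat curve}\label{SS:V}

From now on $C$ is the smooth projective curve with affine equation
$w_0^{27}+w_1^{27}=1$, and
\[
t=w_0^{27}\colon C\to\PP^1,\qquad \tau=\frac{dt}{t}.
\]
The map $t$ has ramification index $27$ at every point over $0,1,\infty$, and it is
unramified over the remaining points. We write $C^\circ$ for the unramified locus.
The form $\tau$ has simple poles over $0$ and $\infty$, zeros of order $26$ over $1$,
and no other zeros or poles. The line bundle $L=\OO_C(12)$ satisfies $L^2\cong K_C$
and $h^0(L)\geq2$.

Uniformisation provides an exact sequence
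\[
0\longrightarrow L\longrightarrow V\longrightarrow L^{-1}\longrightarrow0
\]
and a flat holomorphic $\SL_2$-connection $\nabla^V$ on $V$ with the following
property \cite{Gu67}. Near each point there are a coordinate $\zeta$ and a unimodular
frame $(e_1,e_2)$, with $e_1$ spanning $L$, such that
\[
\nabla^Ve_1=d\zeta\otimes e_2,\qquad\nabla^Ve_2=0 .
\]
(Every square root of $K_C$ occurs, since $V$ may be twisted by a flat line bundle of
order two.) The second fundamental form identifies
$\operatorname{Hom}(L^{-1},L)\subset\End V$ with $K_C$. Let $N$ be the meromorphic
section of $\End V$ corresponding to $\tau$, and put $H=-\nabla^VN/\tau$. If
$\tau=w\,d\zeta$, then in the above frame
\begin{equation}\label{E:NH}
N=\begin{pmatrix}0&w\\0&0\end{pmatrix},\qquad
H=\begin{pmatrix}1&-w'/w\\0&-1\end{pmatrix}.
\end{equation}

\begin{lemma}\label{L:NH}
The section $N$ has the same order as $\tau$ at every point. The section $H$ is
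holomorphic on $C^\circ$ and has at most simple poles elsewhere. Near each point of
$C^\circ$ there is a unimodular holomorphic frame in which
\[
N=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\nabla^V=d+\begin{pmatrix}0&c_V\\ \tau&0\end{pmatrix}
\]
for some holomorphic $1$-form $c_V$.
\end{lemma}
\begin{proof}
The first two statements follow from \eqref{E:NH}. For the third, take $w^{1/2}e_1$
as first vector and complete it to a unimodular frame by an eigenvector of $H$ with
eigenvalue $-1$. Then $N$ and $H$ have the stated form. If the connection matrix is
$\left(\begin{smallmatrix}b&c\\a&-b\end{smallmatrix}\right)$, then
$\nabla^VN=2bN-aH$. Comparing with $\nabla^VN=-\tau H$ gives $b=0$ and $a=\tau$.
\end{proof}

\section{Connections as differential graded modules}\label{S:dg}

We now write holomorphic and flat connections as solutions of one system of
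equations, truncated at two different places.

\subsection{Truncations of the de Rham algebra}

Let $W$ be a complex manifold with complex de Rham algebra $A^{\bullet,\bullet}$, and
let $I$ be the differential ideal generated by $A^{1,0}$. A connection $\D$ on a
smooth complex vector bundle extends to an operator of degree one on bundle-valued
forms. Separating the types $(0,2)$, $(1,1)$ and $(2,0)$ of $\D^2$ gives three
conditions:
\begin{enumerate}
\item $\D^2\equiv0$ modulo $I$ if and only if $\D^{0,1}$ is a holomorphic structure;
\item $\D^2\equiv0$ modulo $I^2$ if and only if, in addition, $\D^{1,0}$ is a
holomorphic connection;
\item $\D^2=0$ if and only if, in addition, this connection is flat.
\end{enumerate}
Atiyah's question thus asks whether a differential graded module over
$A^{\bullet,\bullet}/I$ of this kind which lifts to $A^{\bullet,\bullet}/I^2$ has
some lift to the whole algebra.

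\begin{remark}
The algebra $A^{\bullet,\bullet}/I$ is the function algebra of the $Q$-manifold
$T^{0,1}[1]W$. In the language of \cite[\S6.7]{Pa21}, the module $I/I^2$ plays the
role of the coadjoint module, and $A^{\bullet,\bullet}$ plays that of the Weil
algebra.
\end{remark}

\subsection{The case of rank two}

Let $0\to\OO_W\to E\to\OO_W\to0$ be a holomorphic extension. A smooth splitting gives
a frame $(e_1,e_2)$ with $\dbar e_1=0$ and $\dbar e_2=\gamma\otimes e_1$, where the
$\dbar$-closed form $\gamma\in A^{0,1}$ represents the extension class.

\begin{proposition}\label{P:equations}
A holomorphic $\SL_2$-connection on $E$ is equivalent to a triple
$a,b,c\in A^{1,0}$, through
\[
\D=d+\begin{pmatrix}b&c+\gamma\\a&-b\end{pmatrix},
\]
such that
\begin{enumerate}
\item[(1)] $\dbar a=0$,
\item[(2)] $\dbar b+\gamma\wedge a=0$,
\item[(3)] $\dbar c+\partial\gamma+2b\wedge\gamma=0$.
\end{enumerate}
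The connection is flat if and only if, in addition,
\begin{enumerate}
\item[(4)] $\partial a+2a\wedge b=0$,
\item[(5)] $\partial b+c\wedge a=0$,
\item[(6)] $\partial c+2b\wedge c=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The lower left, upper left and upper right entries of $\D^2$ are
\[
da+2a\wedge b,\qquad db+(c+\gamma)\wedge a,\qquad d(c+\gamma)+2b\wedge(c+\gamma).
\]
Their parts of type $(1,1)$ give (1)--(3), and their parts of type $(2,0)$ give
(4)--(6).
\end{proof}

\subsection{Change of splitting}

Replace $e_2$ by $e_2+ge_1$ for a function $g$. With
$\mu=\left(\begin{smallmatrix}1&g\\0&1\end{smallmatrix}\right)$, the connection
matrix $A$ becomes $\mu^{-1}A\mu+\mu^{-1}d\mu$. Multiplying out, we obtain the
following rule.

\begin{proposition}\label{P:change}
The components in the new splitting are
\[
a'=a,\qquad b'=b-ga,\qquad c'=c+\partial g+2gb-g^2a,\qquad\gamma'=\gamma+\dbar g .
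\]
\end{proposition}

\begin{remark}
This rule suggests the construction below. Suppose that $W$ is fibred over a disc
with coordinate $z$, and that $a=dz$. By (2), the form $b$ restricts to a holomorphic
form on each fibre, and $\gamma$ measures the obstruction to lifting these forms
holomorphically to $W$. Equation (4) says that they vanish. We therefore look for a
relative $1$-form which cannot be lifted, and for which (3) can still be solved.
\end{remark}

\section{A bundle on a family of genus two curves}\label{S:example}

In this section we construct the surface, the bundle and the holomorphic connection.

\subsection{The surface}

Let $S$ be the blow-up of $\PP^1_x\times\PP^1_t$ at $(0,0)$, $(1,1)$ and
$(\infty,\infty)$. For $j\in\{0,1,\infty\}$, let $\Gamma_j$ and $F_j$ be the strict
transforms of $\{x=j\}$ and $\{t=j\}$, and let $R_j$ be the exceptional curve over
$(j,j)$. Let $\Delta$ be the strict transform of $\{x=t\}$. These ten
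\emph{boundary curves} form a simple normal crossing divisor $\Sigma$, and
$\Delta\cap\Gamma_1=\emptyset$.

Let $\overline X$ be the normalisation of $S$ in the field $\C(C)(x,y)$, where
\begin{equation}\label{E:curve}
y^3=\frac{x}{(1-x)(x-t)} .
\end{equation}
Let $X\to\overline X$ be a projective resolution of singularities which is an
isomorphism over the smooth locus. We have morphisms
\[
p\colon X\to S\qquad\text{and}\qquad f\colon X\to C .
\]
Over $C^\circ$ the surface $\overline X$ is smooth and $f$ is a submersion. The fibre
$X_o$ over $o\in C^\circ$ is the smooth model of \eqref{E:curve}. It is a triple cover
of $\PP^1_x$, totally ramified over $0,1,t,\infty$, so it is connected of genus two.
We omit pull-backs of functions, forms and endomorphisms from the notation.

Define the rational function
\[
\psi=(w_0w_1)^3y,\qquad\text{so that}\qquad
\psi^9=\frac{t(1-t)\,x^3}{(1-x)^3(x-t)^3},
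\]
and the rational $1$-forms
\begin{align*}
\xi_0&=\dlog x, &
\rho_0&=\frac13\dlog\frac{x-t}{1-t}-\frac{4+t}{9(1-t)}\,\xi_0,\\
\xi_1&=\dlog\frac xt, &
\rho_1&=-\frac13\dlog\frac{1-x}{1-t}-\frac{1+4t}{9(1-t)}\,\xi_1 .
\end{align*}
They satisfy
\begin{equation}\label{E:identities}
\xi_0-\xi_1=\tau\qquad\text{and}\qquad\rho_1-\rho_0=\dlog\psi .
\end{equation}
The second identity is checked in Appendix \ref{SS:identity}. The forms $\psi\xi_0$
and $\psi\xi_1$ are two lifts of the same relative $1$-form.

\subsection{The bundle and its connection}

Since $\Delta$ and $\Gamma_1$ are disjoint, the sets
\[
U_0=p^{-1}(S\setminus\Delta)\qquad\text{and}\qquad U_1=p^{-1}(S\setminus\Gamma_1)
\]
cover $X$. The next lemma is a count of orders of vanishing, carried out in Appendix
\ref{SS:orders}.

\begin{lemma}\label{L:regular}
The section $\psi N$ of $f^*\End V$ is holomorphic on $U_0\cap U_1$. For $i=0,1$, the
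sections
\[
\psi\xi_i\otimes H,\qquad\psi\rho_i\otimes N,\qquad\psi^2\xi_i\otimes N
\]
of $\Omega^1_X\otimes f^*\End V$ are holomorphic on $U_i$.
\end{lemma}

In particular, $\mu=\id+\psi N$ is a holomorphic automorphism of $f^*V$ over
$U_0\cap U_1$, with inverse $\id-\psi N$.

\begin{definition}
The \textbf{bundle $E$} is obtained by gluing $f^*V|_{U_0}$ and $f^*V|_{U_1}$ along
$\mu$. Its sections are the pairs $(s_0,s_1)$ with $s_0=\mu s_1$ on $U_0\cap U_1$.
\end{definition}

The map $\mu$ induces the identity on $f^*L$ and on $f^*L^{-1}$. Hence $\det E$ is
trivial and there is an exact sequence of vector bundles
\begin{equation}\label{E:extension}
0\longrightarrow f^*L\longrightarrow E\longrightarrow f^*L^{-1}\longrightarrow0 .
\end{equation}

\begin{theorem}\label{T:connection}
The operators
\begin{align*}
\nabla_0&=f^*\nabla^V+\psi\xi_0\otimes H+(\psi\rho_0-\psi^2\xi_0)\otimes N
&&\text{on }U_0,\\
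\nabla_1&=f^*\nabla^V+\psi\xi_1\otimes H+(\psi\rho_1+\psi^2\xi_1)\otimes N
&&\text{on }U_1
\end{align*}
define a holomorphic $\SL_2$-connection on $E$.
\end{theorem}
\begin{proof}
By Lemma \ref{L:regular}, each $\nabla_i$ is a holomorphic connection on $U_i$. It
preserves the determinant because $H$ and $N$ are trace-free.

It remains to prove $\nabla_1=\mu^{-1}\circ\nabla_0\circ\mu$, and it suffices to do so
on the dense open set $p^{-1}(S\setminus\Sigma)$. In a frame given by Lemma
\ref{L:NH}, the components of $\nabla_0$ are
\[
a=\tau,\qquad b=\psi\xi_0,\qquad c=c_V+\psi\rho_0-\psi^2\xi_0,\qquad\gamma=0 .
\]
Apply Proposition \ref{P:change} with the holomorphic function $g=\psi$. By
\eqref{E:identities} we get $a'=\tau$, $b'=\psi(\xi_0-\tau)=\psi\xi_1$ and
\begin{align*}
c'&=c_V+\psi\rho_0-\psi^2\xi_0+d\psi+2\psi^2\xi_0-\psi^2\tau\\
&=c_V+\psi(\rho_0+\dlog\psi)+\psi^2(\xi_0-\tau)
=c_V+\psi\rho_1+\psi^2\xi_1 .
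\end{align*}
These are the components of $\nabla_1$.
\end{proof}

This proves part (i) of Theorem A.

\subsection{Restriction to the fibres}

\begin{proposition}\label{P:fibre}
For every $o\in C^\circ$, the restriction of \eqref{E:extension} to $X_o$ is a
non-split extension of $\OO_{X_o}$ by itself. In particular $h^0(X_o,E)=1$.
\end{proposition}
\begin{proof}
On $X_o$ the bundle $f^*V$ is constant, $N$ is a non-zero constant, and $\psi$ is a
non-zero multiple of $y$. The extension class is therefore a non-zero multiple of the
\v{C}ech class of $y$ for the covering by $\{x\neq t\}$ and $\{x\neq1\}$. Let $P$ be
the point over $x=t$. Suppose that $y=g_0-g_1$, where $g_0$ is holomorphic on
$X_o\setminus\{P\}$ and $g_1$ is holomorphic on $\{x\ne1\}$.

Consider the form
\[
\omega=\frac{dx}{y\,(1-x)(x-t)} .
\]
The function $y$ has simple zeros over $x=0,\infty$ and simple poles over $x=1,t$.
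The form $y\omega$ has double zeros over $x=0,\infty$ and simple poles over $x=1,t$.
Hence $\omega$ is holomorphic on $X_o$.

The residue of $g_0\omega$ at $P$ vanishes by the residue theorem, and $g_1\omega$ is
holomorphic at $P$. But the residue of $y\omega$ at $P$ equals $3/(1-t)\neq0$. This
contradiction shows that the extension does not split. The connecting map
$H^0(\OO_{X_o})\to H^1(\OO_{X_o})$ is thus injective, which gives $h^0(X_o,E)=1$.
\end{proof}

\section{Holomorphic vs flat connections}\label{S:flat}

We show that $E$ is not flat in two ways. The first is topological and excludes all
flat bundles containing $E$. The second uses the component equations and applies to
all pull-backs of $E$.

\subsection{The fundamental group of a fibre}

\begin{proposition}\label{P:pi1}
For every $o\in C^\circ$, the homomorphism $\pi_1(X_o)\to\pi_1(X)$ is trivial.
\end{proposition}
\begin{proof}
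The map $f$ is a smooth fibre bundle over the connected curve $C^\circ$, so it is
enough to treat one fibre. Lift the negative real axis to a path $o(t)$ in $C^\circ$.
In $X_{o(t)}$, let $\Theta_0(t)$ and $\Theta_\infty(t)$ be the preimages of the arcs
$[t,0]$ and $[-\infty,t]$ of $\PP^1_x$. These are connected graphs which vary
continuously with $t$ and meet in the single point over $x=t$.

The complement of their union is a triple cover of the open disc
$\PP^1_x\setminus[-\infty,0]$, totally ramified over the one point $x=1$. It is
therefore an open $2$-cell. Hence $\pi_1(X_{o(t)})$ is generated by loops in
$\Theta_0(t)$ and loops in $\Theta_\infty(t)$. We show that each such loop is
contractible in $X$.

Let $t$ tend to $0$. Near the endpoint of the path, $z=w_0$ is a coordinate on $C$
and $t=z^{27}$. Put $s=x/t$, so that $(t,s)$ are coordinates on $S$ near
$R_0\setminus F_0$. For $|z|<\varepsilon$ and $|s|<2$, the function $v=y(1-x)^{1/3}$
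satisfies $v^3=s/(s-1)$. The corresponding part of $\overline X$ is thus the product
\[
\{|z|<\varepsilon\}\times\Omega,\qquad
\Omega=\{v\in\PP^1:\ |v^3/(v^3-1)|<2\}.
\]
It is smooth, so it is an open subset of $X$. In this product $\Theta_0(t)$ has the
form $\{z\}\times\Theta$, where $\Theta\subset\Omega$ is the fixed graph
$\{s\in[0,1]\}$. Every loop in $\Theta_0(t)$ is therefore freely homotopic to a loop
in $\{0\}\times\Omega$. This set is an open part of the rational curve
$y^3=s/(s-1)$ lying over $R_0$. Its inclusion in $X$ factors through a morphism
$\PP^1\to X$, so the loop is contractible.

For $\Theta_\infty(t)$, use $x'=1/x$, $t'=1/t$ and $y'=w_0^9y$. These satisfy
\eqref{E:curve} again, and the arc $[-\infty,t]$ becomes $[t',0]$. The same argument
applies as $t'$ tends to $0$, with $z=1/w_0$.
\end{proof}

It follows that every flat bundle on $X$ is trivial on $X_o$. If $E$ were a quotient
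of a flat bundle, then $E|_{X_o}$ would be generated by its sections. This is
impossible, since it has rank two and $h^0(X_o,E)=1$. As $E\cong E^*$, it cannot be a
subbundle of a flat bundle either. We have proved part (ii) of Theorem A.

\begin{theorem}\label{T:notflat}
The bundle $E$ admits a holomorphic connection, and it is neither a subbundle nor a
quotient bundle of a flat bundle on $X$.
\end{theorem}

\begin{remark}
Replacing $\psi$ by $\lambda\psi$, for $\lambda\in\C$, gives a family of bundles
$E_\lambda$ with holomorphic connections. The bundle $E_0=f^*V$ is flat, while the
above proofs apply to every $\lambda\neq0$. So flatness is not an open condition
among bundles with a holomorphic connection.
\end{remark}

\subsection{Curvature after pull-back}

Let $\pi\colon Y\to X$ be a surjective holomorphic map from a compact K\"ahler
manifold, and put $h=f\circ\pi$. For a holomorphic connection $\nabla$ on $\pi^*E$,
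let
\[
\kappa(\nabla)\in H^0(Y,\Omega^2_Y\otimes h^*L^{-2})
\]
be the component of its curvature which maps $h^*L$ to $h^*L^{-1}$.

\begin{proposition}\label{P:curvature}
Every holomorphic $\SL_2$-connection $\nabla$ on $\pi^*E$ has $\kappa(\nabla)\neq0$.
\end{proposition}
\begin{proof}
Let $\theta\in H^0(Y,\Omega^1_Y\otimes h^*L^{-2})$ be the second fundamental form of
$h^*L$. If $\theta$ were zero, then $h^*L$ would have a holomorphic connection and so
zero real Chern class. This is impossible, because $h^*L$ is the bundle of a non-zero
effective divisor. Thus $\theta\neq0$, and $\theta\wedge dh=0$ by Lemma \ref{L:CdF}.

Choose a disc in $C^\circ$ consisting of regular values of $h$, with a coordinate $z$
and a frame of $L$. Its preimage in $Y$ has finitely many components $W$. Each of them
is a fibre bundle over the disc with compact connected fibres.

Apply Proposition \ref{P:equations} on such a component. The form $a$ represents
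$\theta$, so $a=\ell\,dz$ for a non-zero holomorphic function $\ell$ on $W$. This
function is constant on the fibres, so it is a function of $z$, and $\partial a=0$.
After shrinking the disc, we may assume that $\ell$ has no zeros on any component.

Suppose that $\kappa(\nabla)=0$, that is, equation (4) holds. Then $a\wedge b=0$, so
$b=\beta a$ for a smooth function $\beta$. Equation (2) becomes
$(\dbar\beta+\gamma)\wedge a=0$. Since $\dbar\beta+\gamma$ has type $(0,1)$, this
gives $\gamma=-\dbar\beta$. Hence the extension splits on the whole fibre $h^{-1}(o)$,
for any point $o$ of the disc.

Some component $Y'$ of this fibre maps onto $X_o$. By Proposition \ref{P:fibre}, the
extension class on $X_o$ is represented by a non-zero antiholomorphic $1$-form. Its
pull-back to the compact K\"ahler manifold $Y'$ is again non-zero and antiholomorphic,
so it is not $\dbar$-exact. This contradicts the splitting.
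\end{proof}

\subsection{Non-solvable structure groups}

Let $\mathcal P$ be the principal $\SL_2(\C)$-bundle of unimodular frames of $E$, and
let $G$ be a connected linear algebraic group which is not solvable. A Levi subgroup
of $G$ is reductive and not a torus. Choose one of its roots which is long in its
simple factor, and let $\iota\colon\SL_2(\C)\to G$ be the associated homomorphism. By
Theorem \ref{T:connection}, the bundle $\mathcal P_G=\mathcal P\times_\iota G$ has a
holomorphic connection.

\begin{theorem}\label{T:groups}
For every surjective holomorphic map $\pi\colon Y\to X$ from a compact K\"ahler
manifold, $\pi^*\mathcal P_G$ has no flat holomorphic connection.
\end{theorem}
\begin{proof}
A flat connection passes to the quotient of $G$ by its unipotent radical, so we may
assume that $G$ is reductive. The coroot of a long root takes values in $\{0,\pm1\}$
on all roots other than that root and its negative. Hence
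$\mathfrak g=\mathfrak{sl}_2\oplus\mathfrak m$, where $\mathfrak m$ is a sum of trivial
representations and copies of the standard representation of $\SL_2(\C)$.

Suppose that a flat connection exists. Pull its connection form back to
$\pi^*\mathcal P$ and decompose it accordingly. We obtain a holomorphic
$\SL_2$-connection $\nabla$ on $\pi^*E$ and a holomorphic $1$-form $\alpha$ with
values in the bundle associated with $\mathfrak m$. That bundle is a sum of copies of
$\OO_Y$ and $\pi^*E$.

In a local frame adapted to $h^*L$, write $\alpha=\alpha_1+\alpha_0+\alpha_{-1}$
according to the weights of the diagonal torus. Since
$[\mathfrak{sl}_2,\mathfrak m]\subset\mathfrak m$ and $\mathfrak m$ has no weight
$-2$, the part of weight $-2$ of the flatness equation reads
\[
\kappa(\nabla)+\tfrac12[\alpha_{-1},\alpha_{-1}]=0 .
\]
The components of $\alpha_{-1}$ come from the projection $\pi^*E\to h^*L^{-1}$, so
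they are global sections of $\Omega^1_Y\otimes h^*L^{-1}$. By Lemma \ref{L:CdF} they
are all proportional to $dh$ on a dense open set, and their wedge products vanish.
Thus $\kappa(\nabla)=0$, contradicting Proposition \ref{P:curvature}.
\end{proof}

The case $G=\GL_2(\C)$ is part (iii) of Theorem A. The choice $Y=X\times\PP^{m-2}$
gives part (ii) of Theorem B.

\subsection{Solvable structure groups}

\begin{proof}[Proof of Theorem B(i)]
Write $G=T\ltimes U$, with $T$ a torus and $U$ unipotent. Let $\mathcal Q$ be a
principal $G$-bundle with a holomorphic connection on a compact K\"ahler manifold. The
$T$-bundle $\mathcal Q/U$ is a tuple of line bundles with holomorphic connections, so
it has a compatible unitary flat connection $d=\partial+\dbar$.

Since $G/T$ is contractible, $\mathcal Q$ has a smooth reduction to $T$, which we
identify with $\mathcal Q/U$. Let $\mathfrak u$ be the associated unitary flat bundle
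with fibre the Lie algebra of $U$. The holomorphic structure of $\mathcal Q$ is
$\dbar+\gamma$, where
\[
\gamma\in A^{0,1}(\mathfrak u),\qquad\dbar\gamma+\tfrac12[\gamma,\gamma]=0 .
\]
It suffices to arrange $\partial\gamma=0$ by a gauge transformation, for then
$d+\gamma$ is a flat connection compatible with the holomorphic structure.

Let $\mathfrak u=\mathfrak u^1\supset\mathfrak u^2\supset\cdots$ be the lower central
series. Its terms are flat subbundles with flat complements. Suppose that
$\partial\gamma$ takes values in $\mathfrak u^k$, and let $\sigma$ be its image in
$\mathfrak u^k/\mathfrak u^{k+1}$. Projecting $\gamma$ along a flat complement shows
that $\sigma$ is $\partial$-exact. It is also $\dbar$-closed, because
$\dbar\partial\gamma=[\partial\gamma,\gamma]$ takes values in $\mathfrak u^{k+1}$.

Hence $\sigma\equiv\partial\dbar\varphi$ modulo $\mathfrak u^{k+1}$, for a smooth
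section $\varphi$ of $\mathfrak u^k$. The gauge transformation $\exp(-\varphi)$
replaces $\gamma$ by $\gamma-\dbar\varphi$ modulo $\mathfrak u^{k+1}$. After it,
$\partial\gamma$ takes values in $\mathfrak u^{k+1}$. The series is finite, so
eventually $\partial\gamma=0$.
\end{proof}

\section{Conclusion: open problems and further research}\label{S:conclusion}

\paragraph*{Summary}
The bundle $E$ is the pull-back of a flat bundle on a curve, reglued by one change of
splitting. The regluing is compatible with a holomorphic connection (Theorem
\ref{T:connection}) and with no flat one (Theorems \ref{T:notflat} and
\ref{T:groups}). This decides Atiyah's question for every dimension, every rank and
every connected linear algebraic structure group. Our arguments do not decide the two
problems below.

\paragraph*{Simply connected manifolds}
By Propositions \ref{P:fibre} and \ref{P:pi1}, the bundle $E$ remains non-trivial on
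the universal cover of $X$, which is a non-compact K\"ahler surface. Can a non-trivial
bundle with a holomorphic connection exist on a simply connected \emph{compact}
K\"ahler manifold?

\paragraph*{Degeneration to flat bundles}
Our example lies in a family whose special member is flat. Is every bundle with a
holomorphic connection on a compact K\"ahler manifold a deformation of a flat bundle?

\appendix
\section{Computations}\label{S:comp}

\subsection{The identity $\rho_1-\rho_0=\dlog\psi$}\label{SS:identity}

Substituting $\xi_1=\xi_0-\tau$ gives
\[
\rho_1-\rho_0=\frac13\bigl(\xi_0-\dlog(1-x)-\dlog(x-t)\bigr)
+\frac23\dlog(1-t)+\frac{1+4t}{9(1-t)}\,\tau .
\]
The first term is $\dlog y$. Since $\dlog(1-t)=-\frac{t}{1-t}\tau$, the other two add
up to
\[
\frac{1-2t}{9(1-t)}\,\tau=\frac19\dlog\bigl(t(1-t)\bigr)=\dlog\bigl((w_0w_1)^3\bigr).
\]

\subsection{Orders along the boundary}\label{SS:orders}

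We assign orders along a boundary curve $Z$ with local equation $u$ as follows.
\begin{itemize}
\item The order of $\psi$ is one ninth of the order of the rational function $\psi^9$
on $S$.
\item A rational $1$-form $\eta$ on $S$ has order at least $r\in\mathbb Z$ if
$u^{-r}\eta$ is a section of $\Omega^1_S(\log\Sigma)$ at the general point of $Z$.
\item If $N$ or $H$ has order at least $k$ at the points of $C$ over $t=j$, we give it
the order $k/27$ along $F_j$ and $R_j$. Along the other four curves we give it the
order $0$.
\end{itemize}
Orders of products are obtained by addition.

\begin{lemma}\label{L:criterion}
Let $\Phi$ be a product of a power of $\psi$, at most one of the forms $\xi_i,\rho_i$,
and one of $N,H$. Let $S'\subset S$ be Zariski open. If $\Phi$ has positive order
along every boundary curve meeting $S'$, then $\Phi$ is holomorphic on $p^{-1}(S')$.
\end{lemma}
\begin{proof}
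Since $X$ is smooth, it suffices to check this at a general point $q$ of each prime
divisor $B$ of $p^{-1}(S')$. If $p(q)\notin\Sigma$, all the factors are holomorphic at
$q$.

Otherwise, let $u_\nu$ be local equations of the one or two boundary curves through
$p(q)$. As $q$ is general, $m_\nu=\ord_B(u_\nu\circ p)$ is positive. Near $p(q)$ the
function $\psi^9$ is a unit times a monomial in the $u_\nu$. The $1$-form has poles
only on $\Sigma$, so it is the monomial given by its orders times a local section of
the vector bundle $\Omega^1_S(\log\Sigma)$. If $f(q)$ lies over $j\in\{0,1,\infty\}$
and $z$ is a coordinate centred at $f(q)$, then $z^{27}$ is a unit times the product
of those $u_\nu$ which define $F_j$ or $R_j$.

Altogether, $\Phi$ is the product of a holomorphic section of $f^*\End V$, possibly a
form with at most a logarithmic pole along $B$, and a meromorphic function. The order
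of this function along $B$ is at least $\sum_\nu m_\nu r_\nu$, where the $r_\nu>0$ are
the orders of $\Phi$. The function therefore vanishes on $B$, which cancels the
logarithmic pole.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:regular}]
The zeros and poles of $x,\ 1-x,\ t,\ 1-t,\ x-t$ on $S$ are all simple, and they are
distributed as follows:
\[
\begin{array}{ll}
\text{zeros:}&
\Gamma_0:\ x;\quad\Gamma_1:\ 1-x;\quad\Delta:\ x-t;\quad F_0:\ t;\quad F_1:\ 1-t;\\
&R_0:\ x,\ t,\ x-t;\quad R_1:\ 1-x,\ 1-t,\ x-t;\\[2pt]
\text{poles:}&
\Gamma_\infty:\ x,\ 1-x,\ x-t;\quad F_\infty:\ t,\ 1-t,\ x-t;\quad
R_\infty:\ \text{all five}.
\end{array}
\]
This gives the row for $\psi$ in the table below. The rows for $N$ and $H$ come from
Lemma \ref{L:NH}.

A form $\dlog v$ has order at least $0$ along every boundary curve. It has order at
least $1$ along a curve on which $v\equiv1$, because
$\dlog v=\frac{v-1}{v}\dlog(v-1)$. We have
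\[
x\equiv1\ \text{on }\Gamma_1,R_1;\qquad
\frac xt\equiv1\ \text{on }\Delta,R_1;\qquad
\frac{x-t}{1-t}\equiv1\ \text{on }\Gamma_1;\qquad
\frac{1-x}{1-t}\equiv1\ \text{on }\Delta .
\]
The coefficient of $\xi_i$ in $\rho_i$ has simple poles along $F_1$ and $R_1$ and no
other poles. This gives the rows for $\xi_i$ and $\rho_i$.

We obtain the following lower bounds. In the second column the curve is $\Gamma_1$
for $i=0$ and $\Delta$ for $i=1$.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|ccccc}
 &\Gamma_0,\Gamma_\infty&\Gamma_1\text{ or }\Delta&F_0,R_0,F_\infty,R_\infty&F_1&R_1\\
\hline
\psi &1/3&-1/3&1/9&1/9&-5/9\\
\xi_i&0&1&0&0&1\\
\rho_i&0&1&0&-1&0\\
N&0&0&-1/27&26/27&26/27\\
H&0&0&-1/27&-1/27&-1/27\\
\hline
\psi\xi_i\otimes H&1/3&2/3&2/27&2/27&11/27\\
\psi\rho_i\otimes N&1/3&2/3&2/27&2/27&11/27\\
\psi^2\xi_i\otimes N&2/3&1/3&5/27&32/27&23/27\\
\psi N&1/3&-1/3&2/27&29/27&11/27
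\end{array}
\]
For $i=0$ the table covers all boundary curves except $\Delta$, and for $i=1$ all
except $\Gamma_1$. Apply Lemma \ref{L:criterion} with $S'=S\setminus\Delta$ for $i=0$,
with $S'=S\setminus\Gamma_1$ for $i=1$, and with $S'=S\setminus(\Delta\cup\Gamma_1)$
for $\psi N$.
\end{proof}

\end{document}
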